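\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Super-Roughness on the Cylinder]
{Super-Roughness of the Ground State of a Random Line Lattice on the
Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the ground state of $k$ nonintersecting directed lines in
a Brownian potential on a cylinder of circumference $N$. The
covariance of the ground state energies at two different line tensions
is computed exactly, first for an integrable discretization with
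finitely many states and then in the continuum limit. It is the mean of
a linear statistic of the Jacobi unitary ensemble. We deduce that, at
any fixed density of lines, the height function diffuses along the
cylinder with a diffusion constant asymptotic to an explicit multiple
of $(\log N)/N$. This proves for the model the cylinder form of the
super-roughness predicted by Toner and DiVincenzo, and it determines
the amplitude.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}
A random line lattice is a planar system of directed lines that avoid
each other and are pinned by a quenched random potential. On the
cylinder $\mathbb{Z}_N\times[0,T]$ such a system is described by the
Hamiltonian
\begin{equation}\label{ham}
\mathcal{H}=\tau p-\sum_{i=1}^k\int_0^T \mathrm{d}B_{X_i(t)}(t).
\end{equation}
The positions $X_1(t),\ldots,X_k(t)\in\mathbb{Z}_N$ of the lines are
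distinct and change by unit steps to the right, $p$ is the total number
of steps, $\tau>0$ is the line tension, and $B_1,\ldots,B_N$ are
independent standard Brownian motions. Minimizing $\mathcal{H}$ is the
$k$-path problem of Brownian last passage percolation \cite{OY} with
periodic boundary conditions. The lines are the level lines of a height
function $h$. Up to an error of at most $k$, the height difference
between the two ends of the cylinder is the winding number
\begin{equation}\label{wind}
W_T=p/N .
\end{equation}
We always evaluate $W_T$ in a (measurably chosen) ground state. Since
lines and vacancies can be interchanged, we assume $1\leq k\leq N/2$.

Line lattices model vortices in superconducting films and steps on
disordered crystal surfaces. They are expected to belong, together with
dimer models with random weights, to the universality class of Cardy
and Ostlund \cite{CO}. Their free energy and its cumulants were
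predicted from the replica Bethe Ansatz by Kardar \cite{Ka} and by Emig
and Kardar \cite{EK}. A guide to the physics literature can be found in
Ref.~\cite{BL}.

A central question about these systems is the size of the height
fluctuations. At a length scale $R$ the height is expected to resemble
a free field with some variance parameter $g(R)$. In isotropic
coordinates this means that
\begin{equation}\label{dict}
\Var\bigl(h(x)-h(0)\bigr)\approx\frac1\pi\int_1^{|x|}g(R)\,
\frac{\mathrm{d}R}{R},\qquad
\Var W_T\approx g(N)\,\frac TN ,
\end{equation}
in the plane and on a long cylinder, respectively. For an ordinary
rough surface $g$ is bounded. Toner and DiVincenzo \cite{TD} predicted
from the renormalization group that the glass phase is instead
\emph{super-rough}: $g(R)$ grows like $\log R$ (see also \cite{HF}).
The variance should thus be of order $\log^2|x|$ in the plane and of
order $(T/N)\log N$ on the cylinder. Variational calculations with
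replica symmetry breaking gave a bounded $g$ \cite{Ko,GL}, and Bethe
Ansatz calculations of the correlations led to conflicting answers
(cf.~\cite{EK,BL}). Simulations, many of them of ground states, support
super-roughness \cite{ZMS,RB,PRLSW}.

As far as we know, the logarithmic growth of $g$ has not been proved for
any model, in either geometry. The closest results are the following.
For a single line on a cylinder, the variance of the winding number was
computed with replicas by Brunet \cite{Br} and was treated rigorously by
Gu and Komorowski (see \cite{GK}). De Luca and Le Doussal recently
studied the free energy distribution of two noncrossing lines on a
cylinder \cite{DL}. Barraquand and Le Doussal found the stationary
measure of finitely many lines in the plane \cite{BL}. Duits and Van
Peski proved that the free energy of a dimer model with gamma weights
has no phase transition, as one expects if it is glassy at all
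temperatures \cite{DV}.

The aim of this paper is to prove the prediction on the cylinder for the
ground state of $\mathcal{H}$. We show that
\begin{equation}\label{main}
\lim_{T\to\infty}\frac{\Var W_T}{T}
=\frac{\sqrt{\rho(1-\rho)}}{2\pi\tau^2}\;\frac{\log k+O(1)}{N},
\qquad \rho=\frac kN ,
\end{equation}
where the $O(1)$ is bounded by an absolute constant
(Theorem~\ref{rough:thm}). This follows from an exact formula, valid for
all $N$ and $k$, for the covariance of the ground state energies at two
tensions (Theorem~\ref{cont:thm}). The same logarithm appears in infinite
volume. There the variance per unit area of the energy change caused by
a change $\epsilon$ of the tension is of order
$\epsilon^2\log(1/|\epsilon|)$ (Theorem~\ref{bulk:thm}). We do not prove
the $\log^2|x|$ law for two points in the plane, and we do not treat
positive temperatures. The heuristic relations \eqref{dict} are not used
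in any proof.

Our strategy shares its broad outline with van Diejen's work on the delta Bose gas on the
circle \cite{vD}. He replaces the continuum problem by an integrable one
on the finitely many lattice points of a dilated alcove, derives
orthogonality from the integrability, and lets the continuum model
inherit the result. We use the lattice points of a dilated
Gelfand--Tsetlin polytope, that is, rectangular tableaux with $k$ rows.
For $k=1$ this is the lattice of Ref.~\cite{vD}. The dynamics on it is
the carrier process of the box-ball system \cite{IKT}, whose stationary
law, mean energy and Gaussian fluctuations are known \cite{KLO,KL}; for
two letters, covariances were studied in Ref.~\cite{KMP}. The main new
step is to combine the Yang--Baxter equation with an orthogonality
relation of Burke type. This reduces the covariance of two energies to a
single product of two tableaux.

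Section~\ref{sec2} introduces the discretization and Section~\ref{sec3}
solves it. The continuum limit is taken in Section~\ref{sec4}.
Section~\ref{sec5} extracts the logarithm.

\section{Discretization of the Line Lattice}\label{sec2}
In this section the Brownian potential is replaced by a word, and the
ground state energy is expressed through a dynamics on a finite set.

\subsection{Configurations}
We identify $\mathbb{Z}_N$ with $\{1,\ldots,N\}$. For $k$-subsets of
$\mathbb{Z}_N$, a \emph{step} $S\to S'$ replaces one element $j\in S$ by
$j+1\notin S$. Any $k$-subset can be reached from any other by steps.

\begin{definition}[Ground State]
A \emph{configuration} $X$ on $[s,t]$ consists of steps
$S_0\to\cdots\to S_p$ and times $s=t_0\leq t_1\leq\cdots\leq t_{p+1}=t$.
It \emph{occupies} $S_i$ at all times in $[t_i,t_{i+1}]$. For a
continuous potential $f:[s,t]\to\mathbb{R}^N$ we write
$f_S=\sum_{j\in S}f_j$ and
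\begin{equation}\label{F}
f(X)=\sum_{i=0}^p\bigl(f_{S_i}(t_{i+1})-f_{S_i}(t_i)\bigr),\qquad
F_T(\tau;f)=\sup_{X\text{ on }[0,T]}\bigl(f(X)-\tau p\bigr).
\end{equation}
We call $f(X)-\tau p$ the \emph{value} of $X$. A \emph{ground state} is a
configuration of maximal value.
\end{definition}

Thus $F_T(\tau):=F_T(\tau;B)$ equals $-\min\mathcal{H}$. The numbers of
steps across two bonds differ by the change in the number of lines
between these bonds. Hence the number of steps across any one bond
differs from $p/N$ by at most $k$.

\subsection{Tableaux}
Tableaux are semistandard with entries in $\{1,\ldots,N\}$, and
$\dim\mu$ is the number of tableaux of shape $\mu$. We use the following
standard facts \cite{Fu}. Tableaux correspond to classes of words modulo
the Knuth relations
\begin{equation}\label{knuth}
yxz\equiv yzx\quad(x<y\leq z),\qquad xzy\equiv zxy\quad(x\leq y<z),
\end{equation}
and they are multiplied by concatenation. The class of a tableau
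contains its row word and its column word. For any word in the class,
the longest weakly increasing (strictly decreasing) subsequence is as
long as the first row (column). The number of factorizations of a
tableau into two tableaux of prescribed shapes is a
Littlewood--Richardson coefficient.

A product of two rectangular Schur functions is multiplicity free
\cite{Ok,Sh}. In particular, for $l\geq l'$ the shapes occurring in
$s_{(l^k)}s_{(l'^k)}$ are
\begin{equation}\label{mu}
\mu(\gamma)=(l+\gamma_1,\ldots,l+\gamma_k,\,l'-\gamma_k,\ldots,l'-\gamma_1),
\qquad l'\geq\gamma_1\geq\cdots\geq\gamma_k\geq0 .
\end{equation}
So for rectangular tableaux $U,V$ there is a unique pair
$R(U,V)=(\tilde V,\tilde U)$ such that $UV=\tilde V\tilde U$ and
$\tilde V,\tilde U$ have the shapes of $V,U$. The map $R$ is a bijection.
Let $H(U,V)$ be the number of cells of $UV$ in the columns whose index
exceeds the widths of both $U$ and $V$. Then $R$ and $H$ are the
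combinatorial $R$-matrix and the energy function of affine crystals of
type $A$ \cite{SW,Sh}. The integrability that we need is the following
known result.

\begin{theorem}[Yang--Baxter Equation \cite{KKM,Sh,IKT}]\label{yb:thm}
Attach an integer label to each rectangular tableau, and put
\[
\hat R\bigl(U[u],V[v]\bigr)=
\bigl(\tilde V[v+H(U,V)],\,\tilde U[u-H(U,V)]\bigr).
\]
Then $\hat R_{12}\hat R_{23}\hat R_{12}=\hat R_{23}\hat R_{12}\hat R_{23}$
on triples of labeled rectangular tableaux.
\end{theorem}

\subsection{The Discrete Model}
Let $w=x_0\cdots x_{n-1}$ be a word. For integer $t$ let $f^w_j(t)$ count
the letters $j$ among $x_0,\ldots,x_{t-1}$, and interpolate linearly. A
\emph{descent} of a sequence is a pair of consecutive terms of which the
first is strictly larger. For an integer $l\geq1$ we put
\begin{equation}\label{G}
G_l(w)=\max\sum_{i=1}^k\bigl(\text{length of }v_i
-l\cdot\text{number of descents of }v_i\bigr),
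\end{equation}
where $v_1,\ldots,v_k$ run over disjoint, possibly empty, subsequences of
$w$.

\begin{proposition}[Lines and Subsequences]\label{lines:prp}
One has $|F_n(l/N;f^w)-G_l(w)|\leq2kl$.
\end{proposition}

\begin{proof}
As long as each step time stays in a given interval $[i,i+1]$, the value
is an affine function of the step times. We may therefore take these
times to be integers. Then $f^w(X)$ counts the indices $i$ for which the
site $x_i$ is occupied during $(i,i+1)$. Each line collects a subsequence
of $w$, and every descent requires a step from $N$ to $1$. There are at
most $p/N+k$ such steps, so $G_l\geq F_n-kl$.

Conversely, $k$ subsequences with $D$ descents in total are collected by
$k$ walkers that make at most $N(D+k)$ unit moves to the right but may
share sites. At each time we park the walkers: one after another they
move right to the first site not yet taken. The resulting set $S$
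contains the positions of all walkers. Neither $S$ nor the total parking
distance $\Pi\in[0,k^2]$ depends on the order of parking, as one sees by
exchanging two consecutive walkers.

When a walker advances from $j$ to $j+1$, park it last. If $j$ is taken
by the others, then $S$ is unchanged and $\Pi$ drops by one. Otherwise
its parking site moves from $j$ to the next free site $j+q$. Then $S$
changes by $q$ steps and $\Pi$ grows by $q-1$. In both cases the number
of steps is one plus the increment of $\Pi$. We obtain a configuration
with $p\leq N(D+k)+k^2$, whence $F_n\geq G_l-2kl$.
\end{proof}

Let $\mathcal{T}_l$ be the set of tableaux of shape $(l^k)$. Starting from
$V_0\in\mathcal{T}_l$, define letters $y_i$, tableaux
$V_{i+1}\in\mathcal{T}_l$ and numbers $a_i$ by
\begin{equation}\label{carrier}
V_i\,x_i=y_i\,V_{i+1},\qquad a_i=H(V_i,x_i).
\end{equation}
So $a_i=1$ if $V_ix_i$ has shape $(l+1,l^{k-1})$, and $a_i=0$ if it has
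shape $(l^k,1)$. The next statement is a cylindric version of Greene's
theorem \cite{Gr}. The link between box-ball energies and paths on a
cylinder goes back to Lam, Pylyavskyy and Sakamoto \cite{LPS}. We give a
direct proof of the form needed here.

\begin{proposition}[Ground State Energy]\label{greene:prp}
For every $V_0\in\mathcal{T}_l$,
\[
0\leq G_l(w)-(a_0+\cdots+a_{n-1})\leq kl .
\]
\end{proposition}

\begin{proof}
For words $u,w$ let $G(u|w)$ be the maximum \eqref{G} for the word $uw$,
restricted to subsequences whose parts in $u$ are weakly increasing.

We first check that $G(u|w)$ depends only on the Knuth class of $u$.
Replacing $zx$ by $xz$ in Eq.~\eqref{knuth} destroys no admissible
subsequence. The opposite replacement only affects a subsequence
$\alpha xz\beta$ that contains both letters, and this subsequence cannot
contain $y$. If $y$ is unused, take instead $\alpha yz\beta$ for the first
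relation and $\alpha xy\beta$ for the second. If $y$ lies in another
subsequence $\alpha'y\beta'$, take the pair $\alpha'yz\beta$,
$\alpha x\beta'$ for the first relation and the pair $\alpha xy\beta'$,
$\alpha'z\beta$ for the second. The new family is admissible, has the same
total length, and has no more descents.

Now let $Vx=yV'$ with $V,V'\in\mathcal{T}_l$, and let $a=H(V,x)$. We
claim that
\begin{equation}\label{rec}
G(V|xw)=G(Vx|w)=G(yV'|w)=G(V'|w)+a .
\end{equation}
If a subsequence has a descent from $V$ into $x$, then deleting its part
in $V$ loses at most $l$ letters and removes that descent. This gives the
first equality. The second is the Knuth invariance.

For the third equality, suppose first that $a=0$, and use the column word
of $V'$. Then $yV'$ begins with $k+1$ strictly decreasing letters, and
each subsequence contains at most one of them. If $y$ is used, it can be
replaced by a smaller unused one. So $G(yV'|w)=G(V'|w)$.

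Suppose next that $a=1$, and use the row word of $V'$. It begins with the
bottom row $b$, and $yb$ is weakly increasing of length $l+1$. Deleting
$y$ shows that $G(yV'|w)\leq G(V'|w)+1$. For the converse take an optimal
family for $G(V'|w)$. If one subsequence meets $b$, prepend $y$ to it. If
one subsequence does not meet $V'$, prepend $yb$ to it, which creates at
most one descent. Either way the score grows by at least one.

In the remaining case the parts in $V'$ are $k$ nonempty chains whose
union lies in $k-1$ rows. This union can thus be covered by fewer than
$k$ chains. View a chain cover as the bipartite matching that joins each
element to its successor. Our matching is not maximum, so it has an
augmenting path. After augmenting, each element that had a successor
still has one. We obtain $k-1$ chains with the same union, whose last
elements are among the former last elements. Attach to each of them the
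continuation in $w$ that belonged to its last element. The score does not
decrease, and one subsequence no longer meets $V'$. This case was treated
above, so Eq.~\eqref{rec} holds.

Since $G(V_n|\emptyset)=kl$, iteration gives
$G(V_0|w)=kl+a_0+\cdots+a_{n-1}$. It remains to note that
$G_l(w)\leq G(V_0|w)\leq G_l(w)+kl$.
\end{proof}

\section{Solution of the Discrete Model}\label{sec3}
From now on the letters $x_0,x_1,\ldots$ are independent and uniform. We
compute the covariance of $G_l$ and $G_{l'}$ for $l\geq l'$.

\subsection{Covariance}
Put $d=N-2k$. Let $\gamma$ be a random partition as in Eq.~\eqref{mu},
with probability proportional to $\dim\mu$, where $\mu=\mu(\gamma)$. With
$\lambda_i=\mu_i+2k+1-i$, Weyl's dimension formula reads
\begin{equation}\label{weyl}
\dim\mu=c_{N,k}\prod_{1\leq i<j\leq2k}(\lambda_i-\lambda_j)
\prod_{i=1}^{2k}\lambda_i(\lambda_i+1)\cdots(\lambda_i+d-1).
\end{equation}
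Let $\mu^+$ be $\mu$ with a cell added to the first row, and define
\begin{equation}\label{beta}
\beta_+=\mathbf{1}_{\{\gamma_1=l'\}}\frac{\dim\mu^+}{N\dim\mu},\qquad
\beta_-=\frac dN\prod_{i=1}^{2k}\Bigl(1-\frac1{\lambda_i}\Bigr).
\end{equation}

\begin{theorem}[Discrete Covariance]\label{disc:thm}
For $w=x_0\cdots x_{n-1}$ and $n\to\infty$,
\begin{subequations}
\begin{align}
\frac1n\E\,G_l(w)&\longrightarrow
\alpha_l:=\frac kN+\frac{k(N-k)}{N(l+k)},\label{dmean}\\
\frac1n\Cov\bigl(G_l(w),G_{l'}(w)\bigr)&\longrightarrow
\Sigma_{l,l'}:=\E\beta_+-\alpha_l\alpha_{l'}
+\Cov\bigl(|\gamma|,\beta_+-\beta_-\bigr).\label{dcov}
\end{align}
\end{subequations}
\end{theorem}

\subsection{Proof}
Choose $U_0\in\mathcal{T}_{l'}$ and $V_0\in\mathcal{T}_l$ uniformly,
independently of each other and of the letters. We pass the letters
through $V$, as in Eq.~\eqref{carrier}, and the output through $U$:
\[
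U_i\,y_i=y_i^*\,U_{i+1},\qquad b_i=H(U_i,y_i),\qquad e_i=H(U_i,V_i).
\]
We also start from $(\tilde V_0,\tilde U_0)=R(U_0,V_0)$ and pass the same
letters through the two widths in the opposite order:
\[
\tilde U_i\,x_i=\tilde y_i\,\tilde U_{i+1},\quad
\tilde V_i\,\tilde y_i=\tilde y_i^*\,\tilde V_{i+1},\qquad
\tilde b_i=H(\tilde U_i,x_i),\quad \tilde a_i=H(\tilde V_i,\tilde y_i).
\]

\begin{lemma}[Conservation Laws]\label{cons:lem}
For all $i\geq0$,
\begin{equation}\label{cons}
s_i:=a_i+b_i=\tilde a_i+\tilde b_i,\qquad e_{i+1}-e_i=a_i-\tilde a_i .
\end{equation}
\end{lemma}

\begin{proof}
Assume inductively that $(\tilde V_i,\tilde U_i)=R(U_i,V_i)$, and give
$(U_i,V_i,x_i)$ the labels $(0,0,0)$. The map
$\hat R_{23}\hat R_{12}\hat R_{23}$ produces $(y_i^*,R(U_{i+1},V_{i+1}))$
with labels
\[
(a_i+b_i,\;e_{i+1}-a_i,\;-b_i-e_{i+1}).
\]
The map $\hat R_{12}\hat R_{23}\hat R_{12}$ produces
$(\tilde y_i^*,\tilde V_{i+1},\tilde U_{i+1})$ with labels
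\[
(\tilde a_i+\tilde b_i,\;e_i-\tilde a_i,\;-e_i-\tilde b_i).
\]
By Theorem~\ref{yb:thm} the two agree. This completes the induction and
gives Eq.~\eqref{cons}.
\end{proof}

The next lemma is an analogue of Burke's theorem (cf.~\cite{OY,KL}).

\begin{lemma}[Orthogonality]\label{orth:lem}
Each triple $(U_i,V_i,x_i)$ is uniformly distributed, and the sequences
$(a_i)$ and $(\tilde a_i)$ have the same law. Moreover,
\begin{equation}\label{orth}
\Cov(a_j,b_i)=\Cov(\tilde b_j,\tilde a_i)=0\qquad\text{for } j>i .
\end{equation}
\end{lemma}

\begin{proof}
The map $(V_0,x_0,\ldots,x_{j-1})\mapsto(y_0,\ldots,y_{j-1},V_j)$ is a
bijection. Hence $U_0$, $y_0,\ldots,y_{j-1}$, $V_j$, $x_j$ are independent
and uniform. The variable $a_j$ is a function of $(V_j,x_j)$, whereas
$b_0,\ldots,b_{j-1}$ and $U_j$ are functions of the others. So $a_j$ is
independent of $b_i$ for $i<j$. It also follows that $(U_i)$ is driven by
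independent uniform letters. Thus $U_j$ is uniform, and $(b_i)$ has the
law of the sequence in Eq.~\eqref{carrier} with width $l'$. Finally,
$(\tilde V_0,\tilde U_0)$ is uniform because $R$ is a bijection. All of
this therefore applies to the second system with $l$ and $l'$
interchanged.
\end{proof}

\begin{lemma}[One Step]\label{step:lem}
The shape of $U_0V_0$ is distributed as $\mu(\gamma)$. With this
identification $e_0=|\gamma|$, and
\[
\E a_0=\alpha_l,\quad \E b_0=\alpha_{l'},\quad
\E(a_0b_0\mid\gamma)=\beta_+,\quad
\E(s_0\mid\gamma)=1+\beta_+-\beta_- .
\]
\end{lemma}

\begin{proof}
Each tableau with a shape $\mu(\gamma)$ is the product of exactly one pair
$(U_0,V_0)$. This gives the law of $\gamma$, and $e_0=|\gamma|$ by the
definition of $H$. Given $\gamma$, the tableau $U_0V_0$ is uniform. By
Pieri's rule the shape $\nu$ of $U_0V_0x_0$ then arises from $\mu$ by
adding a cell, with probability $\dim\nu/(N\dim\mu)$.

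Write $U_0V_0x_0=U_0\,y_0\,V_1$. A weakly increasing subsequence of the
word on the right has at most $l'+1+l$ letters. This bound is attained if
and only if $U_0y_0$ has such a subsequence of length $l'+1$ and $y_0V_1$
has one of length $l+1$, because both must contain $y_0$. The same
reasoning applies to strictly decreasing subsequences of length $k+1+k$.
Hence
\[
a_0b_0=\mathbf{1}_{\{\nu_1=l+l'+1\}},\qquad
(1-a_0)(1-b_0)=\mathbf{1}_{\{\nu_{2k+1}=1\}} .
\]
The first event has conditional probability $\beta_+$. By Weyl's formula,
adding a cell in row $2k+1$ multiplies $\dim\mu$ by
$d\prod_i(1-1/\lambda_i)$, so the second has conditional probability
$\beta_-$. Now use $s_0=1+a_0b_0-(1-a_0)(1-b_0)$. In the same way
\[
1-\E a_0=\frac{\dim(l^k,1)}{N\dim(l^k)}=\frac{N-k}N\cdot\frac l{l+k}
=1-\alpha_l ,
\]
and likewise for $b_0$.
\end{proof}

We can now prove Theorem~\ref{disc:thm}. Equation~\eqref{dmean} follows
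from Proposition~\ref{greene:prp} and the last two lemmas. By
Proposition~\ref{greene:prp} and Eq.~\eqref{cons}, the sums
$\sum_{i<n}a_i$ and $\sum_{i<n}\tilde a_i$ stay within a bounded distance
of $G_l(w)$, and the sums $\sum_{i<n}\tilde b_i$ and $\sum_{i<n}b_i$ stay
within a bounded distance of $G_{l'}(w)$. Changing one letter changes
$G_l(w)$ by at most one, since deleting a term never increases the number
of descents. By the Efron--Stein inequality, all these quantities have
variance $O(n)$. Together with Eq.~\eqref{orth} this gives
\begin{equation}\label{half}
\Cov\bigl(G_l(w),G_{l'}(w)\bigr)
=\sum_{0\leq i\leq j<n}\Cov(\tilde a_j,\tilde b_i)+O(\sqrt n).
\end{equation}

We evaluate $Q_n=\sum_{0\leq i\leq j<n}\Cov(\tilde a_j-a_j,s_i)$ in two
ways. First, pair $\tilde a_j$ with $s_i=\tilde a_i+\tilde b_i$ and $a_j$
with $s_i=a_i+b_i$. By Lemma~\ref{orth:lem} the terms
$\Cov(\tilde a_j,\tilde a_i)$ and $\Cov(a_j,a_i)$ cancel, and
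$\Cov(a_j,b_i)$ survives only for $i=j$. Thus
\[
Q_n=\sum_{0\leq i\leq j<n}\Cov(\tilde a_j,\tilde b_i)-n\Cov(a_0,b_0).
\]
Second, the sum over $j$ telescopes by Eq.~\eqref{cons}. Since $e_n$ is
bounded,
\[
Q_n=\sum_{i<n}\Cov(e_i-e_n,s_i)=n\Cov(e_0,s_0)+O(\sqrt n).
\]
Comparing with Eq.~\eqref{half}, we see that the limit in
Eq.~\eqref{dcov} exists and equals $\Cov(a_0,b_0)+\Cov(e_0,s_0)$. By
Lemma~\ref{step:lem} this is $\Sigma_{l,l'}$. \qed

\section{Continuum Limit}\label{sec4}
In this section we let the widths of the tableaux tend to infinity and
transfer Theorem~\ref{disc:thm} to the Hamiltonian \eqref{ham}.

\subsection{Covariance and Winding}
Let $\langle\,\cdot\,\rangle$ denote the average in the Jacobi unitary
ensemble, that is, with respect to the probability density on $[0,1]^k$
proportional to
\begin{equation}\label{jue}
\prod_{i=1}^k(1-z_i)^{N-2k}\prod_{1\leq i<j\leq k}(z_i-z_j)^2 .
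\end{equation}

\begin{theorem}[Covariance and Winding]\label{cont:thm}
Let $\tau,\tau'>0$ and $r=(\tau-\tau')/(\tau+\tau')$. Then
\begin{subequations}
\begin{align}
\lim_{T\to\infty}\frac1T\E F_T(\tau)&=\frac{k(N-k)}{N\tau},\label{cmean}\\
\lim_{T\to\infty}\frac1T\Cov\bigl(F_T(\tau),F_T(\tau')\bigr)
&=\Bigl\langle\sum_{i=1}^k\frac{z_i}{\sqrt{z_i+r^2(1-z_i)}}\Bigr\rangle,
\label{ccov}\\
D_{N,k}(\tau):=\lim_{T\to\infty}\frac1T\Var W_T
&=\frac1{4N^2\tau^2}\Bigl\langle\sum_{i=1}^k\frac{1-z_i}{\sqrt{z_i}}
\Bigr\rangle .\label{cwind}
\end{align}
\end{subequations}
Moreover, $(W_T-\E W_T)/\sqrt T$ converges in law to a centered Gaussian
variable with variance $D_{N,k}(\tau)$.
\end{theorem}

For the proof we assume $\tau\geq\tau'$ and put
\begin{equation}\label{scale}
l=\lfloor Nm\tau\rfloor,\qquad l'=\lfloor Nm\tau'\rfloor,\qquad
\tau_m=\frac l{Nm},\qquad\tau'_m=\frac{l'}{Nm},
\end{equation}
where the integer $m$ tends to infinity.

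\subsection{The Jacobi Ensemble}

\begin{lemma}\label{lim:lem}
As $m\to\infty$, $N\Sigma_{l,l'}+k^2/N$ converges to the right-hand side
of Eq.~\eqref{ccov}.
\end{lemma}

\begin{proof}
Put $\sigma=N(\tau+\tau')/2$, $\delta=N(\tau-\tau')/2$ and
$\zeta_i=\delta+\gamma_i/m$. Up to $O(1/m)$, the numbers $\lambda_j/m$ are
the $\sigma\pm\zeta_i$. By Eq.~\eqref{weyl}, a multiple of $\dim\mu$ that
depends only on $m,N,k$ converges uniformly to
\[
J(\zeta;\sigma)=\prod_i\zeta_i(\sigma^2-\zeta_i^2)^d
\prod_{i<j}(\zeta_i^2-\zeta_j^2)^2
\]
on $\Omega_\sigma=\{\sigma\geq\zeta_1\geq\cdots\geq\zeta_k\geq\delta\}$. The
same multiple of $\dim\mu^+$ also converges to $J$. Put
$Y=m(d-N\beta_-)+mN\beta_+$, so that
\[
N\Cov(|\gamma|,\beta_+-\beta_-)=\Cov\Bigl(\sum_i\zeta_i,Y\Bigr).
\]
The product $(d-N\beta_-)\dim\mu$ is a polynomial in the $\lambda_j$. With
the above normalization, $m$ times this product converges uniformly to
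\[
d\sum_i\Bigl(\frac1{\sigma+\zeta_i}+\frac1{\sigma-\zeta_i}\Bigr)J
=\partial_\sigma J .
\]
The term $mN\beta_+$ gives a Riemann sum for the integral of $J$ over the
face $\zeta_1=\sigma$. In particular $\E\beta_+=O(1/m)$. These two
contributions are the two terms of the Leibniz rule, so for every
polynomial $\phi$
\[
\E\bigl(\phi(\zeta)Y\bigr)\longrightarrow
\frac{\partial_\sigma\int_{\Omega_\sigma}\phi J\,\mathrm{d}\zeta}
{\int_{\Omega_\sigma}J\,\mathrm{d}\zeta},
\]
where $\delta$ is held fixed. Taking $\phi=\sum_i\zeta_i$ and $\phi=1$, we
obtain
\[
\Cov\Bigl(\sum_i\zeta_i,Y\Bigr)\longrightarrow
\partial_\sigma\,
\frac{\int_{\Omega_\sigma}(\sum_i\zeta_i)J\,\mathrm{d}\zeta}
{\int_{\Omega_\sigma}J\,\mathrm{d}\zeta}.
\]
The substitution $\zeta_i^2=\delta^2+(\sigma^2-\delta^2)z_i$ turns the
normalized measure $J\,\mathrm{d}\zeta$ into the ensemble \eqref{jue},
which does not depend on $\sigma$. Since $r=\delta/\sigma$, we have
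$\partial_\sigma\zeta_i=z_i/\sqrt{z_i+r^2(1-z_i)}$. Finally,
$N\alpha_l\alpha_{l'}\to k^2/N$.
\end{proof}

\subsection{Regeneration}
We need to interchange the limit $T\to\infty$ with $m\to\infty$ and with
$\tau'\to\tau$. For this we cut the ground state into short pieces. Fix
$S_*=\{1,\ldots,k\}$ and an interval $K=[\tau_-,\tau_+]\subset(0,\infty)$
that contains $\tau$ and $\tau'$ in its interior.

\begin{lemma}\label{holder:lem}
Suppose that $|f_j(t)-f_j(s)|\leq\kappa|t-s|^{1/3}$ for all $j$ on an
interval of length $T$. Maximize the value over configurations on this
interval, each end being either free or fixed at $S_*$. The maximum is
attained. Every maximizer has $p\leq32(k\kappa/\tau)^3T$, and its value is
at most $k\kappa T^{1/3}(p+1)^{2/3}$ in modulus.
\end{lemma}

\begin{proof}
By H\"older's inequality $|f(X)|\leq k\kappa T^{1/3}(p+1)^{2/3}$. A
configuration with $p\geq1$ that is at least as good as the constant one
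at $S_*$ thus satisfies $\tau p\leq2k\kappa T^{1/3}(2p)^{2/3}$. For bounded
$p$ the configurations form a compact set.
\end{proof}

Write $\mathbf{1}=(1,\ldots,1)$ and let $\mathbf{1}_{S_*}$ be the indicator
vector of $S_*$.

\begin{lemma}[Pinning]\label{pin:lem}
Let $0<\varepsilon<\tau_-/2$ and
$\varphi(t)=Mt(\mathbf{1}_{S_*}-\frac kN\mathbf{1})$, where $M$ is
sufficiently large in terms of $N$ and $K$. Let $\mathcal{O}$ be the open
ball of radius $\varepsilon$ around $\varphi$ in the supremum norm on
$[0,1]$. If $f-f(0)$ restricted to $[0,1]$ lies in $\mathcal{O}$, then for
every tension in $K$, every maximizer on an interval containing $[0,1]$
occupies $S_*$ at time $1/2$. The ends may be free or fixed.
\end{lemma}

\begin{proof}
Put $v=f-f(0)-\varphi$. For a configuration on $[s,t]\subset[0,1]$,
summation by parts gives
\begin{equation}\label{parts}
v(X)-\tau p\leq v_{S_p}(t)-v_{S_0}(s)-(\tau-2\varepsilon)p .
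\end{equation}
Let $p_0$ be such that any $k$-subset can be reached from any other in at
most $p_0$ steps. A configuration on $[0,1/2]$ that never occupies $S_*$
has value at most $\varphi_{S_*}(1/2)-M/2+2k\varepsilon$. A competitor with
the same ends may go to $S_*$ at time $0$ and leave it at time $1/2$. Its
value is at least $\varphi_{S_*}(1/2)-2k\varepsilon-2p_0\tau_+$. For large
$M$ a maximizer therefore occupies $S_*$ at some time in $[0,1/2]$, and
likewise at some time in $[1/2,1]$. Between these two times the constant
configuration maximizes $\varphi(X)$. By Eq.~\eqref{parts} it is then
strictly better than any other.
\end{proof}

Consider the potentials
\[
f^{(m)}(t)=\frac1m\bigl(f^w(Nm^2t)-m^2t\,\mathbf{1}\bigr),\qquad
f^{(\infty)}=B-\bar B\,\mathbf{1},\qquad \bar B=\frac1N\sum_jB_j ,
\]
where $w=x_0x_1\cdots$. For each $m\leq\infty$ the blocks
$\omega_i=f^{(m)}(i+\cdot)-f^{(m)}(i)$, $i\geq0$, viewed as functions on
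$[0,1]$, are independent and identically distributed. By the invariance
principle in H\"older spaces \cite{La}, they converge in law as
$m\to\infty$ to the blocks of $f^{(\infty)}$, in the H\"older norm of
exponent $1/3$. By Kolmogorov's criterion, all moments of this norm are
bounded uniformly in $m$.

Choose $\varepsilon$ such that the boundary of $\mathcal{O}$ has
probability zero for $m=\infty$. The set $\mathcal{O}$ itself has positive
probability for $m=\infty$, because the components of $\varphi$ add up to
zero. Hence $\mathbb{P}(\omega_0\in\mathcal{O})$ is bounded below for
$m_0\leq m\leq\infty$. In the following $m$ lies in this range.

Let $\theta_i$ be the least $j\geq1$ with $\omega_{i+j}\in\mathcal{O}$. If
$\omega_i\in\mathcal{O}$, let $\xi_i(\tau)$ be the maximal value of a
configuration from $S_*$ to $S_*$ on $[i+\frac12,i+\theta_i+\frac12]$.
Otherwise let $\xi_i(\tau)=0$. This stationary sequence has three
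properties.

\begin{itemize}
\item[(i)] For $\tau\in K$, both $|\xi_0(\tau)|$ and the number of steps of
any corresponding maximizer are bounded by a random variable whose fourth
moment is bounded uniformly in $m$. This follows from
Lemma~\ref{holder:lem}, since $\theta_0$ has geometric tails and the
H\"older constant on a union of blocks is at most the sum of their
H\"older constants.

\item[(ii)] The difference
$F_T(\tau;f^{(m)})-\sum_{i<\lfloor T\rfloor}\xi_i(\tau)$ stays bounded in
$L^2$ as $T\to\infty$. Indeed, by Lemma~\ref{pin:lem} a ground state splits
into maximizers at the midpoints of the blocks in $\mathcal{O}$. The
difference involves only the two end pieces and the last nonzero term of
the sum. Their lengths have geometric tails, so their values and their
numbers of steps are bounded as in (i).

\item[(iii)] The variable $\xi_0\mathbf{1}_{\{\theta_0<j\}}$ depends only on
$\omega_0,\ldots,\omega_{j-1}$, whereas $\xi_j$ depends only on
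$\omega_j,\omega_{j+1},\ldots$. Therefore
\[
|\Cov(\xi_0(\tau),\xi_j(\tau'))|\leq
\|\xi_0(\tau)\|_4\,\|\xi_0(\tau')\|_2\,\mathbb{P}(\theta_0\geq j)^{1/4},
\]
which decays exponentially in $j$, uniformly in $m$ and in
$\tau,\tau'\in K$.
\end{itemize}

It follows that $T^{-1}\E F_T(\tau;f^{(m)})\to\E\xi_0(\tau)$ and that
\begin{multline}\label{series}
\lim_{T\to\infty}\frac1T
\Cov\bigl(F_T(\tau;f^{(m)}),F_T(\tau';f^{(m)})\bigr)\\
=\sum_{j\geq0}\Cov(\xi_0(\tau),\xi_j(\tau'))
+\sum_{j\geq1}\Cov(\xi_0(\tau'),\xi_j(\tau)).
\end{multline}

\subsection{Energy}
For integer $T$ and $n=Nm^2T$ we have
\[
F_T(\tau_m;f^{(m)})=\frac1m\Bigl(F_n(l/N;f^w)-\frac{kn}N\Bigr).
\]
By Proposition~\ref{lines:prp} and Theorem~\ref{disc:thm}, for finite $m$
we thus have $\E\xi_0(\tau_m)=mk(N-k)/(l+k)$, and the series
\eqref{series} at $(\tau_m,\tau'_m)$ equals $N\Sigma_{l,l'}$.

By Skorokhod's theorem we may assume that each block converges almost
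surely in the H\"older norm. The indicators of $\omega_i\in\mathcal{O}$ then
converge as well. By Lemma~\ref{holder:lem} the numbers of steps remain
bounded, so $\xi_i(\tau_m)$ converges almost surely to the variable
$\xi_i(\tau)$ of $f^{(\infty)}$. By (i) the means and covariances converge,
and by (iii) so does the series \eqref{series}. Hence
\begin{equation}\label{ximean}
\E\xi_0(\tau)=\frac{k(N-k)}{N\tau}\qquad(m=\infty),
\end{equation}
and the series for $m=\infty$ equals $\lim_mN\Sigma_{l,l'}$.

Finally, $F_T(\tau)=F_T(\tau;f^{(\infty)})+k\bar B(T)$. The last term is
independent of $f^{(\infty)}$ and has variance $k^2T/N$. With
Lemma~\ref{lim:lem} this proves Eqs.~\eqref{cmean} and \eqref{ccov}.

\subsection{Winding}
Now let $m=\infty$. The potentials $B$ and $f^{(\infty)}$ have the same
ground states. The function $\xi_i$ is convex in $\tau$, and if a maximizer
has $p_i$ steps, then $-p_i$ is a subgradient. (We put $p_i=0$ if
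$\omega_i\notin\mathcal{O}$.) The mean \eqref{ximean} is differentiable. So
at a given $\tau$ the two one-sided derivatives of $\xi_i$ have the same
mean, and hence they agree almost surely. Thus $p_i=-\xi_i'(\tau)$ almost
surely, whichever maximizer is chosen. As in (ii), the difference
$NW_T-\sum_{i<\lfloor T\rfloor}p_i$ stays bounded in $L^2$.

As $\tau'\to\tau$, the quotients $(\xi_i(\tau')-\xi_i(\tau))/(\tau-\tau')$
converge almost surely to $p_i$. They are bounded by numbers of steps, so
they satisfy the bounds in (i) and (iii) uniformly in $\tau'$. Their
covariance series therefore converges to that of $(p_i)$. By
Eq.~\eqref{ccov},
\begin{equation}\label{psi}
\begin{split}
&\lim_{T\to\infty}\frac1T\Var\bigl(F_T(\tau)-F_T(\tau')\bigr)
=\Bigl\langle\sum_i\psi_r(z_i)\Bigr\rangle,\\
&\psi_r(z)=2\sqrt z-\frac{2z}{\sqrt{z+r^2(1-z)}} .
\end{split}
\end{equation}
We conclude that the limit $D_{N,k}(\tau)$ exists and that
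\[
N^2D_{N,k}(\tau)=\lim_{\tau'\to\tau}\frac1{(\tau-\tau')^2}
\Bigl\langle\sum_i\psi_r(z_i)\Bigr\rangle .
\]
One has $0\leq\psi_r(z)/r^2\leq(1-z)/\sqrt z$, and the upper bound is the
limit as $r\to0$. Dominated convergence gives Eq.~\eqref{cwind}. The
Gaussian limit follows from the central limit theorem for functions of an
independent sequence \cite[Theorem~21.1]{Bi}, since $p_0$ is approximated
exponentially well in $L^2$ by functions of finitely many blocks. This
completes the proof of Theorem~\ref{cont:thm}. \qed

\begin{remark}
For $N=2$ there is an independent check. The steps occur at the
$2\tau$-extrema of $B_1-B_2$. These form a renewal process \cite{NP} whose
spacings have mean $2\tau^2$ and variance $8\tau^4/3$. Hence
$D_{2,1}=1/(12\tau^2)$, in agreement with Eq.~\eqref{cwind}.
\end{remark}

\section{Super-Roughness}\label{sec5}
In this last section we evaluate the formulas of Theorem~\ref{cont:thm} for
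many lines. The logarithm comes from the hard edge $z=0$ of the Jacobi
ensemble.

\subsection{Height Fluctuations}
Write $u_i=4^{-i}\binom{2i}i$ for $i\geq0$.

\begin{theorem}[Super-Roughness]\label{rough:thm}
For all $1\leq k\leq N/2$ and $\tau>0$,
\begin{subequations}
\begin{align}
D_{N,k}(\tau)&=\frac{k(N-k)}{2N^2\tau^2}\sum_{i=1}^k
\frac{(N-2i+\frac12)\,u_i\,u_{i-1}\,u_{k-i}\,u_{N-k-i}}
{(N-i)(N-i+1)\,u_{N-i}\,u_{N-i+1}}\label{exact}\\
&=\frac{\sqrt{k(N-k)}}{2\pi N^2\tau^2}\bigl(\log k+O(1)\bigr),\label{asym}
\end{align}
\end{subequations}
with an absolute implied constant. In particular, if $N\to\infty$ and
$k/N\to\rho\in(0,\frac12]$, then
\begin{equation}
\frac{N}{\log N}\,D_{N,k}(\tau)\longrightarrow
\frac{\sqrt{\rho(1-\rho)}}{2\pi\tau^2}.
\end{equation}
\end{theorem}

\begin{proof}
We follow a standard method for moments of classical ensembles
(cf.~\cite{MS}). Let $P_n(z)=P_n^{(0,d)}(1-2z)$ be the Jacobi polynomial,
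so that $P_n(0)=1$. The functions
$\phi_n=\sqrt{2n+d+1}\,(1-z)^{d/2}P_n$ are orthonormal on $[0,1]$, and the
one-point function of the ensemble \eqref{jue} is
$\varrho=\sum_{n<k}\phi_n^2$.

The operator $L=z(1-z)\partial_z+\frac12-z$ is skew-symmetric and maps
$\phi_n$ into the span of $\phi_0,\ldots,\phi_{n+1}$. Hence
$L\phi_n=c_n\phi_{n+1}-c_{n-1}\phi_{n-1}$ for some constants $c_n$, with
$c_{-1}=0$. The sum over $n<k$ of $(z(1-z)\phi_n^2)'=2\phi_nL\phi_n$ then
telescopes, and we find
\[
\bigl(z(1-z)\varrho\bigr)'=k(N-k)\,(1-z)^dP_kP_{k-1}.
\]
Here the constant is fixed by $\varrho(0)=\sum_{n<k}(2n+d+1)=k(N-k)$.
Integration by parts gives
\begin{equation}\label{ibp}
\int_0^1\frac{1-z}{\sqrt z}\,\varrho\,\mathrm{d}z
=2k(N-k)\int_0^1P_kP_{k-1}\,z^{-1/2}(1-z)^d\,\mathrm{d}z .
\end{equation}
The polynomials $Q_j(z)=P_j^{(-1/2,d)}(1-2z)$ are orthogonal for the
weight on the right. Their norms and the connection formula
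\cite[\S18.3 and Eq.~18.18.14]{NIST} read
\begin{gather*}
\int_0^1Q_j^2\,z^{-1/2}(1-z)^d\,\mathrm{d}z
=\frac{u_j}{(2j+d+\frac12)\,u_{j+d}},\\
P_n=\sum_{j=0}^n\bigl(2j+d+\tfrac12\bigr)\,u_{j+d}\,u_{n-j}\,
\frac{\sqrt\pi\,\Gamma(n+j+d+1)}{\Gamma(n+j+d+\frac32)}\,Q_j .
\end{gather*}
Insert these in Eq.~\eqref{ibp}, put $j=k-i$, and use
$\sqrt\pi\,\Gamma(q)/\Gamma(q+\frac12)=1/(qu_q)$ for $q\geq1$. With
Eq.~\eqref{cwind} this yields Eq.~\eqref{exact}.

For the asymptotics, recall that $u_i=(\pi i)^{-1/2}(1+O(1/i))$ for
$i\geq1$, and that $u_i$ is of order $(i+1)^{-1/2}$ for all $i\geq0$. For
$i\leq k/2$ the summand in Eq.~\eqref{exact} equals
\[
\frac1{\pi i\sqrt{k(N-k)}}\Bigl(1+O\Bigl(\frac1i+\frac ik\Bigr)\Bigr).
\]
These terms add up to $(\log k+O(1))/(\pi\sqrt{k(N-k)})$. For $i>k/2$ we
use $N-2i\leq2(N-k-i)$. The summand is then
$O\bigl(k^{-1}N^{-1/2}(k-i+1)^{-1/2}\bigr)$, and these terms add up to
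$O((kN)^{-1/2})$. This proves Eq.~\eqref{asym}.
\end{proof}

\subsection{Infinite Volume}
A change of the tension tilts the lines. If the response had a finite
variance per unit area, the variance of the energy change would be
quadratic in the change of the tension. It is larger by a logarithm.

\begin{theorem}[Response to a Tilt]\label{bulk:thm}
Let $k/N\to\rho\in(0,\frac12]$ and $\chi=\rho(1-\rho)$. Then
\begin{equation}\label{bulk}
\lim_{N\to\infty}\lim_{T\to\infty}
\frac{\Var\bigl(F_T(\tau)-F_T(\tau')\bigr)}{NT}
=\int_0^{4\chi}\psi_r(z)\,\frac{\sqrt{4\chi-z}}{2\pi(1-z)\sqrt z}\,
\mathrm{d}z .
\end{equation}
For fixed $\rho$ and $\tau$, and for $\epsilon=\tau'-\tau\to0$, this equals
\begin{equation}
\frac{\sqrt\chi}{2\pi\tau^2}\,\epsilon^2\log\frac1{|\epsilon|}
+O(\epsilon^2).
\end{equation}
\end{theorem}

\begin{proof}
By Wachter's law \cite{Wa,Co}, the measures $N^{-1}\varrho(z)\,\mathrm{d}z$
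converge weakly to the measure against which $\psi_r$ is integrated in
Eq.~\eqref{bulk}. Since $\psi_r$ is continuous on $[0,1]$,
Eq.~\eqref{bulk} follows from Eq.~\eqref{psi}.

The range $z\leq r^2$ contributes $O(r^2)$, because $\psi_r\leq2\sqrt z$.
For $z>r^2$ we have $\psi_r(z)=r^2(1-z)z^{-1/2}(1+O(r^2/z))$. The integral
therefore equals
\[
\frac{r^2}{2\pi}\int_{r^2}^{4\chi}\frac{\sqrt{4\chi-z}}z\,\mathrm{d}z+O(r^2)
=\frac{2\sqrt\chi}\pi\,r^2\log\frac1{|r|}+O(r^2).
\]
Finally, $|r|=|\epsilon|/(2\tau+\epsilon)$.
\end{proof}

\subsection{The Amplitude}
We end by translating Eq.~\eqref{asym} into the normalization used in
physics. This subsection is an interpretation and makes no further
rigorous claim.

By Eq.~\eqref{cmean} the optimal value per unit area is $\chi/\tau$. Its
Legendre transform is the elastic energy density $-2\sqrt{j\chi}$, where
$j=\chi/\tau^2$ is the number of steps per unit area. The Hessian of this
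energy in the slopes $(\rho,j)$ has determinant $\tau^2/\chi$ and
$jj$-entry $\tau^3/(2\chi)$. In coordinates that make the Hessian
isotropic, the aspect ratio $T/N$ of the cylinder becomes
$\mathcal{M}=2\sqrt\chi\,T/(\tau^2N)$. Theorem~\ref{rough:thm} then takes
the form
\[
\Var W_T\approx g(N)\,\mathcal{M},\qquad g(N)=\frac{\log N}{4\pi},
\]
in which both the density and the tension have dropped out. Inserted in the
first relation of Eq.~\eqref{dict}, this $g$ gives the variance
$\mathcal{A}\log^2|x|$ for the phase $2\pi(h(x)-h(0))$, with
$\mathcal{A}=1/2$. This is the zero-temperature amplitude that was
estimated numerically in Refs.~\cite{ZMS,RB,PRLSW}. We conjecture that the
planar law holds with this value.

\begin{thebibliography}{99}

\bibitem{BL} G. Barraquand and P. Le Doussal, A stationary model of
non-intersecting directed polymers, J. Phys. A \textbf{56} (2023), 045001.

\bibitem{Bi} P. Billingsley, \emph{Convergence of Probability Measures},
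Wiley, New York, 1968.

\bibitem{Br} \'E. Brunet, Fluctuations of the winding number of a directed
polymer in a random medium, Phys. Rev. E \textbf{68} (2003), 041101.

\bibitem{CO} J.L. Cardy and S. Ostlund, Random symmetry-breaking fields and
the XY model, Phys. Rev. B \textbf{25} (1982), 6899.

\bibitem{Co} B. Collins, Product of random projections, Jacobi ensembles and
universality problems arising from free probability, Probab. Theory Related
Fields \textbf{133} (2005), 315--344.

\bibitem{DL} A. De Luca and P. Le Doussal, Free energy distribution for two
non-crossing directed polymers on the cylinder, arXiv:2611.23981.

\bibitem{vD} J.F. van Diejen, Diagonalization of an integrable
discretization of the repulsive delta Bose gas on the circle, Comm. Math.
Phys. \textbf{267} (2006), 451--476.

\bibitem{DV} M. Duits and R. Van Peski, The Gamma-disordered Aztec diamond,
preprint, 2025.

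\bibitem{EK} T. Emig and M. Kardar, Probability distributions of line
lattices in random media from the 1D Bose gas, Nuclear Phys. B \textbf{604}
(2001), 479--510.

\bibitem{Fu} W. Fulton, \emph{Young Tableaux}, Cambridge University Press,
Cambridge, 1997.

\bibitem{GL} T. Giamarchi and P. Le Doussal, Elastic theory of flux lattices
in the presence of weak disorder, Phys. Rev. B \textbf{52} (1995), 1242.

\bibitem{Gr} C. Greene, An extension of Schensted's theorem, Adv. Math.
\textbf{14} (1974), 254--265.

\bibitem{GK} Y. Gu and T. Komorowski, Some recent progress on the periodic
KPZ equation, arXiv:2408.14174.

\bibitem{HF} T. Hwa and D.S. Fisher, Vortex glass phase and universal
susceptibility variations in planar arrays of flux lines, Phys. Rev. Lett.
\textbf{72} (1994), 2466.

\bibitem{IKT} R. Inoue, A. Kuniba and T. Takagi, Integrable structure of
box-ball systems: crystal, Bethe ansatz, ultradiscretization and tropical
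geometry, J. Phys. A \textbf{45} (2012), 073001.

\bibitem{KKM} S.-J. Kang, M. Kashiwara, K.C. Misra, T. Miwa, T. Nakashima and
A. Nakayashiki, Affine crystals and vertex models, Internat. J. Modern Phys.
A \textbf{7}, Suppl. 1A (1992), 449--484.

\bibitem{Ka} M. Kardar, Replica Bethe ansatz studies of two-dimensional
interfaces with quenched random impurities, Nuclear Phys. B \textbf{290}
(1987), 582--602.

\bibitem{Ko} S.E. Korshunov, Replica symmetry breaking in vortex glasses,
Phys. Rev. B \textbf{48} (1993), 3969.

\bibitem{KL} A. Kuniba and H. Lyu, Large deviations and one-sided scaling
limit of randomized multicolor box-ball system, J. Stat. Phys. \textbf{178}
(2020), 38--74.

\bibitem{KLO} A. Kuniba, H. Lyu and M. Okado, Randomized box-ball systems,
limit shape of rigged configurations and thermodynamic Bethe ansatz, Nuclear
Phys. B \textbf{937} (2018), 240--271.

\bibitem{KMP} A. Kuniba, G. Misguich and V. Pasquier, Current correlations,
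Drude weights and large deviations in a box-ball system, J. Phys. A
\textbf{55} (2022), 244006.

\bibitem{LPS} T. Lam, P. Pylyavskyy and R. Sakamoto, Rigged configurations
and cylindric loop Schur functions, Ann. Inst. Henri Poincar\'e D \textbf{5}
(2018), 513--555.

\bibitem{La} J. Lamperti, On convergence of stochastic processes, Trans.
Amer. Math. Soc. \textbf{104} (1962), 430--435.

\bibitem{MS} F. Mezzadri and N.J. Simm, Moments of the transmission
eigenvalues, proper delay times, and random matrix theory. I, J. Math. Phys.
\textbf{52} (2011), 103511.

\bibitem{NP} J. Neveu and J. Pitman, Renewal property of the extrema and tree
property of the excursion of a one-dimensional Brownian motion, S\'eminaire
de Probabilit\'es XXIII, Lecture Notes in Math. 1372, Springer, 1989,
239--247.

\bibitem{OY} N. O'Connell and M. Yor, Brownian analogues of Burke's theorem,
Stochastic Process. Appl. \textbf{96} (2001), 285--304.

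\bibitem{Ok} S. Okada, Applications of minor summation formulas to
rectangular-shaped representations of classical groups, J. Algebra
\textbf{205} (1998), 337--367.

\bibitem{NIST} F.W.J. Olver et al. (eds.), \emph{NIST Handbook of
Mathematical Functions}, Cambridge University Press, Cambridge, 2010.

\bibitem{PRLSW} A. Perret, Z. Ristivojevic, P. Le Doussal, G. Schehr and
K.J. Wiese, Super-rough glassy phase of the random field XY model in two
dimensions, Phys. Rev. Lett. \textbf{109} (2012), 157205.

\bibitem{RB} H. Rieger and U. Blasum, Ground-state properties of
solid-on-solid models with disordered substrates, Phys. Rev. B \textbf{55}
(1997), R7394.

\bibitem{SW} A. Schilling and S.O. Warnaar, Inhomogeneous lattice paths,
generalized Kostka polynomials and $A_{n-1}$ supernomials, Comm. Math. Phys.
\textbf{202} (1999), 359--401.

\bibitem{Sh} M. Shimozono, Affine type A crystal structure on tensor products
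of rectangles, Demazure characters, and nilpotent varieties, J. Algebraic
Combin. \textbf{15} (2002), 151--187.

\bibitem{TD} J. Toner and D.P. DiVincenzo, Super-roughening: a new phase
transition on the surfaces of crystals with quenched bulk disorder, Phys.
Rev. B \textbf{41} (1990), 632.

\bibitem{Wa} K.W. Wachter, The limiting empirical measure of multiple
discriminant ratios, Ann. Statist. \textbf{8} (1980), 937--957.

\bibitem{ZMS} C. Zeng, A.A. Middleton and Y. Shapir, Ground-state roughness
of the disordered substrate and flux lines in $d=2$, Phys. Rev. Lett.
\textbf{77} (1996), 3204.

\end{thebibliography}

\end{document}
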